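\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\exc}{exc}

\title{Limit Theorems for Every Day of Majority Dynamics:\\ The First Day Decides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

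\begin{abstract}
We study majority dynamics on $G_{n,p}$ from a fixed red--blue coloring. Berkowitz and Devlin proved a central limit theorem for the number of red vertices after one day. For $np(1-p)\ge n^{C/\log\log n}$ and nearly balanced colorings, we find the limit law after any fixed number of days. It is Gaussian for as long as the lead is sublinear. We also remove their restriction on the initial coloring from the one-day theorem.

In the same range of $p$, and for every initial coloring, we show that with high probability the color that leads after one day gains on every later day until it is unanimous. An initial lead of $\Delta$ therefore wins with probability $\Phi\big(\Delta\sqrt{2p/(\pi(1-p))}\big)+o(1)$. In this range, this proves a conjecture of Berkowitz and Devlin and the optimal ``power of few'' conjecture of Tran and Vu. It strengthens a recent theorem of Goel and Sah, which needs a lead of order $\sqrt n$ and polynomial average degree.
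\end{abstract}

\section{Introduction}
In \emph{majority dynamics}, each vertex of a graph is red or blue. Once a day, all vertices simultaneously take the color held by most of their neighbors, and a vertex facing a tie keeps its color. On a random graph the first day is the easiest to analyze, because the coloring is still independent of the edges. That independence is then lost, and the sparser the graph, the more days pass before one color pulls away. We follow the process through all of these days, even when it starts from an exact tie.

\subsubsection*{Notation}
Let $G\sim G_{n,p}$ have vertex set $V$, adjacency matrix $A$ and neighborhoods $N(v)$. Put
\[
q=1-p,\qquad d=np,\qquad \sigma=\sqrt{npq}.
\]
The initial coloring is deterministic unless we say otherwise. The red and blue sets after $t$ days are $R_t$ and $B_t$, and $x_v^t$ is $1$ on $R_t$ and $-1$ on $B_t$. The \emph{lead} is $S_t=|R_t|-|B_t|$, and we name the colors so that $\Delta=S_0\ge0$. A color \emph{wins} if at some time every vertex holds it. Limits are taken as $n\to\infty$, and \emph{with high probability} means with probability $1-o(1)$. We write $Z$ for a standard Gaussian, $\Phi$ for its distribution function, and $\Rightarrow$ for convergence in distribution.

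\subsubsection*{Previous results for random graphs}
Berkowitz and Devlin \cite{BD} proved that $|R_1|$ is asymptotically Gaussian when $\sigma\to\infty$ and $\log(1/\mu)=o(\log\sigma)$. Here $\mu=\PP(W\ge0)\PP(W\le0)$ for $W=\Bin(|R_0|,p)-\Bin(|B_0|,p)$. They asked for the distribution of $|R_t|$ on later days \cite[Question 2]{BD}. They also conjectured that, for $p\ge(1+\eps)\log n/n$, the color ahead after one day gains on every later day until it wins \cite[Conjecture 8]{BD}. Sah and Sawhney \cite{SS} treated the dense case $\min(p,q)\ge(\log n)^{-1/16}$, $\Delta\le(\log n)^{1/4}$. There they described the first two days, showed that the first leader wins, and found the probability that red wins.

Tran and Vu \cite{TV1} discovered that a bounded lead suffices when $p$ is constant. Above the connectivity threshold they showed that a lead of order $1/p$ suffices, and conjectured that the right order is $p^{-1/2}$ \cite{TV2}. Jaffe \cite{Jaffe} lowered the required lead to order
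\[
\max\Big\{p^{-1/2}e^{C\sqrt{\log(1/p)}},\ p^{-3/2}n^{-1/2}\Big\},
\]
and Kim and Tran \cite{KT} proved a similar bound for small $p$.

For a uniformly random coloring, whose lead has order $\sqrt n$, Benjamini, Chan, O'Donnell, Tamuz and Tan \cite{BCOTT} conjectured near-unanimity whenever $d\to\infty$. After progress in \cite{FKM,CKLT,Jaffe,KT}, Goel and Sah \cite{GS} recently proved unanimity for $d\ge n^\eps$, for every fixed $\eps>0$. They leave open both smaller leads and subpolynomial degrees.

\subsubsection*{Our results}
Our main results assume that
\begin{equation}\label{range}
np(1-p)\ge n^{C_0/\log\log n},
\end{equation}
where $C_0$ is a sufficiently large absolute constant. The limit laws involve universal constants $\rho_t>0$ and odd increasing functions $\Psi_t:\mathbb R\to(-1,1)$ with $\Psi_t'(0)=2\rho_t$, defined in Section \ref{sect:main}. For example,
\[
\rho_0=\frac1{\sqrt{2\pi}},\qquad \rho_1=\frac{e^{-1/\pi}}{\sqrt{2\pi}},\qquad \Psi_1(\theta)=\Phi\big(\theta+\sqrt{2/\pi}\big)+\Phi\big(\theta-\sqrt{2/\pi}\big)-1.
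\]
Set
\[
a_t=2\rho_t\,\frac d\sigma,\qquad M_t=a_1a_2\cdots a_{t-1}\quad(M_1=1),\qquad \alpha=\frac{a_0\Delta}{\sqrt n}=\Delta\sqrt{\frac{2p}{\pi q}}.
\]

\begin{theorem}\label{thm:main}
Assume \eqref{range}, and suppose $\alpha\to\alpha_0<\infty$. Fix $t\ge2$ and let $\Gamma=M_t/\sqrt n$, which is a positive constant times $\sqrt{(np/q)^{t-1}/n}$. The following limits hold jointly with $S_1/\sqrt n\Rightarrow\alpha_0+Z$, with the same $Z$.
\begin{itemize}
\item[(i)] If $\Gamma\to0$, then $S_t/(M_t\sqrt n)\Rightarrow\alpha_0+Z$.
\item[(ii)] If $\Gamma\to c\in(0,\infty)$, then $S_t/n\Rightarrow\Psi_{t-1}\big(c(\alpha_0+Z)/(2\rho_{t-1})\big)$.
\item[(iii)] If $\Gamma\to\infty$, then $S_t/n\Rightarrow\sign(\alpha_0+Z)$.
\end{itemize}
\end{theorem}

Thus, for these colorings, $|R_t|$ obeys a central limit law exactly when $(np/q)^{t-1}=o(n)$. For the first day, we remove the hypothesis on $\mu$ from \cite[Theorem 1]{BD}.

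\begin{theorem}\label{thm:dayone}
Suppose only that $\sigma\to\infty$. For any initial coloring, let $\nu=\sum_v\PP(v\in R_1)\PP(v\in B_1)$. Then $\Var|R_1|=(1+o(1))\nu$. If $\nu\to\infty$, then $(|R_1|-\EE|R_1|)/\sqrt\nu\Rightarrow Z$. If $\nu\to\nu_0<\infty$, then $|B_1|$ converges to a Poisson variable of mean $\nu_0$. So $|R_1|$ obeys a central limit law if and only if its variance tends to infinity.
\end{theorem}

The difficulty in Theorem \ref{thm:main} is that $S_t/n$ is far smaller than the error of any Gaussian approximation to a vertex's neighborhood. We therefore use such approximations for a coarser purpose: to show that every vertex has about $a_t$ neighbors on the brink of changing color in each direction. A single change of color on day $t$ then causes about $a_t$ changes on day $t+1$. Consequently $S_{t+1}-a_tS_t$ is insensitive to any one edge, and a Fourier identity shows that its variance is small. Its mean is controlled by symmetry.

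Several ingredients come from earlier work. The limiting Gaussian process is the \emph{cavity process} of Kanoria and Montanari \cite{KM}, who used it to follow a small bias on regular trees for a fixed number of steps. We add bounds that let the number of steps grow. Sorting vertices by their color histories, and comparing a neighborhood with an independent one conditioned on its history, follows \cite{SS,GS}. Those papers rely on enumeration of graphs with given degrees. We condition on the colors alone, which gives an exact conditional law and needs no enumeration. Comparing nearby colorings through nearly tied vertices appears in \cite{CKLT}, and Fourier analysis in the edges appears in \cite{BD}.

\subsubsection*{Applications}
The next theorem places no condition on the initial coloring.

\begin{theorem}\label{thm:winner}
Assume \eqref{range}. With high probability $S_1\ne0$, the color ahead after the first day strictly increases its lead on each later day until it wins, and it wins within $O(\log n/\log\sigma)$ days. Moreover,
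\[
\PP(\text{red wins})=\Phi\left(\Delta\sqrt{\frac{2p}{\pi(1-p)}}\right)+o(1).
\]
\end{theorem}

\begin{corollary}\label{cor}
Assume \eqref{range}.
\begin{itemize}
\item[(a)] For each $\eps>0$ there is a $K$ such that, for large $n$, a lead of $K\sqrt{q/p}$ wins with probability at least $1-\eps$. A lead of $o(\sqrt{q/p})$ wins with probability $1/2+o(1)$.
\item[(b)] From a uniformly random coloring, the initial majority wins with high probability.
\end{itemize}
\end{corollary}

In the range \eqref{range}, Theorem \ref{thm:winner} is the conjecture of Berkowitz and Devlin, part (a) is the conjecture of Tran and Vu, and part (b) gives the conjecture of \cite{BCOTT}. For instance, at $p=n^{-0.9}$ the threshold lead is $n^{0.45}$, whereas \cite{GS} needs $n^{0.5}$ and \cite{Jaffe} needs $n^{0.85}$.

We do not prove these conjectures in full. Our method follows the process for a small multiple of $\log\log n$ days. Both our lower bound on $\rho_t$ and our error terms deteriorate too quickly to go further, and this is the reason for \eqref{range}. A natural step toward smaller degrees is the following.

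\begin{question}
Is $\rho_t\ge t^{-O(1)}$, or at least $\rho_t\ge e^{-O(t)}$?
\end{question}

\subsection*{Outline of paper}
Section \ref{sect:lemmas} lists the known results we use. Section \ref{sect:main} derives Theorem \ref{thm:main} from two propositions, which are proved in Section \ref{sect:props}. Section \ref{sect:dayone} proves Theorem \ref{thm:dayone}, and Section \ref{sect:apps} gives the applications. Two lemmas are proved in the Appendix.

\section{Known technical lemmas}\label{sect:lemmas}

\noindent\textbf{Freedman's inequality} \cite{Freedman}\textbf{:} Let $(I_i)$ be adapted to a filtration $(\mathcal F_i)$, with $|I_i|\le1$ and $\sum_i\EE[I_i^2\mid\mathcal F_{i-1}]\le m$. With probability $1-O(e^{-c\log^2n})$,
\[
\Big|\sum_i\big(I_i-\EE[I_i\mid\mathcal F_{i-1}]\big)\Big|\le(\sqrt m+1)\log^2n.
\]

\noindent\textbf{Local limit bound} (see \cite{Pitman})\textbf{:} Let $W$ be hypergeometric, or a signed sum of independent Bernoulli variables, with standard deviation $s$. For all integers $j$, we have $\PP(W=j)=O(1/s)$ and $s\,\PP(W=j)=\Phi'((j-\EE W)/s)+O(1/s)$.

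\medskip
\noindent\textbf{Bentkus's inequality} \cite{Bentkus}\textbf{:} Let $W_i$ be independent centered vectors in $\mathbb R^k$ whose sum has nonsingular covariance $\Sigma$. On every convex set, the law of $\sum W_i$ and the law $N(0,\Sigma)$ differ by $O\big(k^{1/4}\sum_i\EE|\Sigma^{-1/2}W_i|^3\big)$.

\medskip
\noindent\textbf{Association:} Random variables are \emph{associated} if any two increasing functions of them have nonnegative covariance. Independent variables are associated, as are jointly Gaussian variables with nonnegative covariances \cite{Pitt}. Association is preserved by independent unions and by taking increasing functions. For associated $W_v$ with finite variances and any reals $c_v$, Newman's inequality \cite{Newman} states that
\[
\Big|\EE e^{i\sum c_vW_v}-\prod_v\EE e^{ic_vW_v}\Big|\le\frac12\sum_{u\ne v}|c_uc_v|\Cov(W_u,W_v).
\]

\begin{lemma}\label{lem:first}
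Suppose $\sigma\to\infty$. If $p\Delta/\sigma\to0$, then $\EE S_1=(1+o(1))a_0\Delta$ and $(S_1-\EE S_1)/\sqrt n\Rightarrow Z$. If $p\Delta/\sigma$ is bounded away from $0$, then $S_1=\Omega(n)$ with high probability.
\end{lemma}

\begin{proof}
By \cite[Theorem 1]{BD}, we always have $\Var S_1=O(n)$. If $p\Delta=O(\sigma)$, the same theorem gives $\Var|R_1|\sim n\mu$ and a central limit law. The Berry--Esseen theorem gives $\EE S_1/n=2\Phi(p\Delta/\sigma)-1+o(1)$, which proves the second claim. In the first case $\mu\to1/4$. By the local limit bound, turning one blue vertex red changes the next color of each other vertex with probability $(2\rho_0+o(1))p/\sigma$, and so raises $\EE S_1$ by $(2+o(1))a_0$. It takes $\Delta$ such changes to pass from lead $-\Delta$ to lead $\Delta$, and $\EE S_1$ is odd in the initial lead.
\end{proof}

Versions of the next lemma appear in \cite{BCOTT,TV2}.

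\begin{lemma}\label{lem:takeover}
Assume \eqref{range}. There is an absolute constant $K$ such that, with high probability, the following holds for every coloring of $G$ with a positive lead $S$. Put $\theta=pS/\sigma$. After one day at most $Kn/\theta^2$ vertices are blue. If $\theta\ge K$, the lead increases strictly each day until red wins, which takes $O(\log n/\log\sigma)$ days.
\end{lemma}

\begin{proof}
Let $J$ be the all-ones matrix. With high probability $\|A-pJ\|=O(\sigma)$ by \cite{Vu}, and all degrees are at least $0.9d$. Let $x$ be the coloring and $B$ its blue set. A vertex $v$ that is blue the next day has $((A-pJ)x)_v\le-pS$, which gives the first claim. If $|B|\le n/4$, such a vertex also has $((A-pJ)\one_B)_v\ge0.2d$, so there are $O(|B|/d)$ of them. For $K\ge8$ large enough, these two bounds give the second claim.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sect:main}

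\subsubsection*{Set up: the cavity process}
Let $\xi_0$ be a uniform sign. We recursively define signs $\xi_t$ and a centered Gaussian sequence $(\varphi_t)$, independent of $\xi_0$, by
\[
\EE\varphi_s\varphi_t=Q_{st}:=\EE\xi_s\xi_t,\qquad Y_t=\varphi_t+\sum_{s<t}r_{ts}\xi_s,\qquad \xi_{t+1}=\sign Y_t.
\]
Here $r_{ts}$ is the derivative at $\theta=0$ of $\EE\xi_t$ when $\varphi_s$ is replaced by $\varphi_s+\theta$ and the earlier coefficients are held fixed. In particular $r_{ts}=0$ for $s\ge t$. Let $\rho_t$ be the density of $Y_t$ at $0$, and let $\Psi_t(\theta)=\EE\sign(Y_t+\theta)$. The process is symmetric under a global change of sign, so $\EE\xi_t=0$ and $\Psi_t$ is odd.

For a word $\tau=(\tau_0,\dots,\tau_t)\in\{\pm1\}^{t+1}$ and a vector of shifts $\theta=(\theta_s)$, put
\[
\pi_\theta(\tau)=\frac12\,\PP\Big(\tau_{s+1}\Big(\varphi_s+\sum_{k<s}r_{sk}\tau_k+\theta_s\Big)>0\text{ for all }s<t\Big).
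\]
Then $\pi(\tau):=\pi_0(\tau)$ is the probability that $(\xi_0,\dots,\xi_t)=\tau$. For $s<t$, let $f(\tau,s)$ be the value of $\tau_{s+1}\,\partial\pi_\theta(\tau)/\partial\theta_s$ at $\theta=0$. It is the density of $Y_s$ at zero jointly with the word $\tau$. For $k\le t$ and $s<t$, summing over words of length $t+1$ gives
\begin{equation}\label{identities}
r_{ks}=\sum_\tau\tau_k\tau_{s+1}f(\tau,s),\qquad \rho_s=\sum_{\tau:\,\tau_{s+1}=1}f(\tau,s)=\sum_{\tau:\,\tau_{s+1}=-1}f(\tau,s).
\end{equation}
The following bounds are proved in the Appendix.

\begin{lemma}\label{lem:gauss}
There is an absolute constant $C_1\ge10$ such that the following hold for every $t\ge0$, with $K_t=\exp(C_1^{t+1})$.
\begin{itemize}
\item[(i)] The matrix $(Q_{sk})_{s,k\le t}$ has least eigenvalue at least $1/K_t$, and $1/K_t\le\rho_t\le K_t$.
\item[(ii)] For $\tau\in\{\pm1\}^{t+2}$, the first and second partial derivatives of $\pi_\theta(\tau)$ are bounded by $K_t$, and $f(\tau,s)\le K_t\sqrt{\pi(\tau)}$.
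\item[(iii)] The two words $(1,\dots,1,\pm1)$ of length $t+2$ have $\pi(\tau)\ge1/K_t$.
\end{itemize}
\end{lemma}

\subsubsection*{Set up: two propositions}
For the rest of this section and the next we assume \eqref{range}. In particular $\log\sigma\ge(\log n)^{0.95}$ for large $n$. Put
\[
T_*=\lfloor\gamma\log\log n\rfloor,\qquad \Lambda=\exp\big((\log n)^{1/10}\big),
\]
where the absolute constant $\gamma>0$ is so small that $C_1^{T_*+3}\le(\log n)^{1/20}$. We take $C_0=3/\gamma$. We write $\Ot(y)$ for a quantity of absolute value at most $\Lambda^{O(1)}y$, with an absolute constant in the exponent. This notation absorbs powers of $\log n$, and also $K_t$ and $2^t$ for $t\le T_*+1$. Note that $a_t\ge\sigma/\Lambda$ for $t\le T_*$. An event holds \emph{with overwhelming probability} if it fails with probability $n^{-\omega(1)}$, uniformly in the parameters.

Both propositions assume that $p\le p_0$ for a fixed $p_0<1$, so that $d/\sigma=\Theta(\sigma)$. They involve a parameter $\beta$ with
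\begin{equation}\label{beta}
\sigma^{-1/10}\le\beta\le\exp\big(-(\log n)^{3/4}\big),\qquad\text{and we set}\quad\eps_t=\beta^{10^{-t}}.
\end{equation}
For $t\le T_*+1$ we have $\eps_t\le\exp(-(\log n)^{0.7})$, so any fixed positive power of $\eps_t$ dominates $\Ot(1)$ factors.

The \emph{score} of $v$ on day $t$ is
\[
g_v^t=\sum_aA_{va}x_a^t+\tfrac12x_v^t\in\mathbb Z+\tfrac12,\qquad\text{so that}\quad x_v^{t+1}=\sign g_v^t.
\]
We need to allow a slight alteration of the first step. A \emph{system} consists of an initial coloring, a vertex $w$, and integers $h_v\in[-2,2]$ that are functions of $N(w)$. The number $h_v$ is added to $g_v^0$, and later days are unaltered. Ordinary majority dynamics is the case $h=0$.

For $\tau\in\{\pm1\}^{t+1}$, let $V(\tau)$ be the set of vertices whose \emph{history} $(x_v^0,\dots,x_v^t)$ equals $\tau$. For $s<t$, $j\in\{\frac12,\frac32\}$ and $k\in\{0,1\}$, let
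\[
V(\tau,s,j,k)=\{v\in V(\tau):\ |g_v^s|=j,\text{ and }|g_v^i|>k\text{ for all }i<t\text{ with }i\ne s\}.
\]
Let $\cB_t$ be the event that $p|S_s|\le\beta\sigma$ for $s=0$ and for all $s<t$. Let $\cP_t$ be the event that, for every vertex $u$ and all such $\tau,s,j,k$,
\begin{align}
\big|\,|N(u)\cap V(\tau)|-d\,\pi(\tau)\big|&\le\eps_t\,d,\label{Pa}\\
\big|\,|N(u)\cap V(\tau,s,j,k)|-\tfrac d\sigma f(\tau,s)\big|&\le\eps_t\,\tfrac d\sigma.\label{Pb}
\end{align}

\begin{proposition}\label{prop:counts}
Let $p\le p_0$ and $t\le T_*$, and let $\beta$ satisfy \eqref{beta}. In any system, with overwhelming probability, $\cB_t$ implies both $\cP_t$ and
\begin{equation}\label{nonlinear}
\big|S_{t+1}/n-\Psi_t(pS_t/\sigma)\big|\le\eps_{t+1}.
\end{equation}
\end{proposition}

The typical size of $S_t$ will be $\lambda_t=M_t(\sqrt n+a_0\Delta)$.

\begin{proposition}\label{prop:linear}
Let $p\le p_0$ and $1\le t<T_*$, let $\beta$ satisfy \eqref{beta}, and suppose $p\lambda_t/\sigma\le\beta/\log^2n$. Then, with high probability, ordinary majority dynamics satisfies
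\[
|S_s-M_sS_1|\le\lambda_s(\log n)^{-1/3}\qquad\text{for all }1\le s\le t+1.
\]
\end{proposition}

\subsubsection*{The evolution of the lead, assuming the propositions}
Here $\Delta$ is arbitrary. By passing to subsequences, we may assume that one of two cases holds.

\medskip
\textbf{Case 1:} $p\Delta/\sigma$ is bounded away from $0$, or $q\to0$. Lemma \ref{lem:first} shows that $p|S_1|/\sigma\to\infty$ in probability. (When $q\to0$, use $p\sqrt n/\sigma=\sqrt{p/q}\to\infty$.) So Lemma \ref{lem:takeover} applies from day $1$.

\medskip
\textbf{Case 2:} $p\Delta/\sigma\to0$ and $p\le p_0$. By Lemma \ref{lem:first}, with high probability
\[
(\log n)^{-1/4}\le|S_1|/\lambda_1\le(\log n)^{1/4}.
\]
Put $\beta_1=\sigma^{-1/10}$, $\eta=\beta_1^{10^{-T_*-1}}$ and $\beta_2=\sqrt\eta$. Both $\beta_1$ and $\beta_2$ satisfy \eqref{beta}. Let $T$ be the least $t\ge1$ with $p\lambda_t/\sigma>\beta_2/\log^2n$. We have $a_s\ge\sqrt\sigma$ for $s\le T_*$, and $\sigma/p\le n$. Hence $T\le2+\log n/\log\sigma\le T_*$, by the choice of $C_0$. Proposition \ref{prop:linear} with $\beta=\beta_2$ shows that, with high probability,
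\begin{equation}\label{linear}
S_s=(1+o(1))M_sS_1\qquad\text{uniformly for }1\le s\le T.
\end{equation}
In particular $\theta=pS_T/\sigma$ satisfies $|\theta|\ge\beta_2/\log^3n$. If $|\theta|\ge\log n$, then Lemma \ref{lem:takeover} applies from day $T$.

Suppose that $|\theta|<\log n$. By \eqref{linear} and the bound $\Delta\le\lambda_T/a_0$, every earlier day has $p|S_s|/\sigma\le\beta_1$. Proposition \ref{prop:counts} with $\beta=\beta_1$ now gives $|S_{T+1}/n-\Psi_T(\theta)|\le\eta$. The function $\Psi_T$ is odd and increasing, with $\Psi_T'(0)\ge1/\Lambda$ and $\Psi_T''=\Ot(1)$ by Lemma \ref{lem:gauss}. So $|\Psi_T(\theta)|\ge\beta_2/\Lambda^{O(1)}$, which is much larger than $\eta$. Therefore
\begin{equation}\label{laststep}
S_{T+1}=(1+o(1))\,n\Psi_T(\theta),\qquad p|S_{T+1}|/\sigma\ge\sqrt\sigma>|\theta|,
\end{equation}
and Lemma \ref{lem:takeover} applies from day $T+1$.

\subsubsection*{Derivation of Theorem \ref{thm:main}}
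Since $\alpha$ is bounded, $p\Delta/\sigma\to0$ and $\lambda_1=\Theta(\sqrt n)$. Lemma \ref{lem:first} gives $S_1/\sqrt n\Rightarrow\alpha_0+Z$. In Case 1 we have $q\to0$, so $\Gamma\to\infty$, and (iii) follows from Lemma \ref{lem:takeover}. In Case 2 we use the identity $pM_{t-1}/\sigma=M_t/(2\rho_{t-1}n)$ and pass to a further subsequence.

If $t\le T$, then $\Gamma\to0$ and (i) follows from \eqref{linear}. If $t=T+1$, then
\[
\theta=(1+o(1))\frac{\Gamma}{2\rho_{t-1}}\cdot\frac{S_1}{\sqrt n}.
\]
For bounded $\Gamma$, parts (i) and (ii) now follow from \eqref{laststep}, using $\Psi_{t-1}'(0)=2\rho_{t-1}$ for (i). For $\Gamma\to\infty$, part (iii) follows from Lemma \ref{lem:takeover}. Finally, if $t\ge T+2$, then $\Gamma\to\infty$, and (iii) again follows from Lemma \ref{lem:takeover}. \qed

\section{Derivations of Propositions \ref{prop:counts} and \ref{prop:linear}}\label{sect:props}

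\subsection*{Proof of Proposition \ref{prop:counts}}
We need an estimate for sums of independent vectors, proved in the Appendix. In it, $e_t$ is the unit vector in coordinate $t$.

\begin{lemma}\label{lem:row}
Let $p\le p_0$, $t\le T_*$, $\eps=\eps_t$, $\tau'\in\{\pm1\}^{t+1}$ and $\theta\in\mathbb R$. Let $(X_a)$ be a family of vectors in $\{\pm1\}^{t+1}$ in which each word $\omega$ occurs $n(\pi(\omega)+\Ot(\eps))$ times. Let $I_a$ be independent Bernoulli variables of mean $p$. Suppose that $g=m+\sum_a(I_a-p)X_a$ takes values in $(\mathbb Z+\frac12)^{t+1}$, where $m$ is deterministic and
\begin{equation}\label{mean}
m^k/\sigma=\sum_{s<k}r_{ks}\tau'_s+\theta\one_{k=t}+\Ot(\eps^{1/2})\qquad(0\le k\le t).
\end{equation}
Let $\tau=(\tau',\pm1)$.
\begin{itemize}
\item[(i)] The event that $\tau_{s+1}g^s>0$ for all $s<t$ has probability $2\pi(\tau')+\Ot(\eps^{1/2})$. The event that this holds for all $s\le t$ has probability $2\pi_{\theta e_t}(\tau)+\Ot(\eps^{1/2})$.
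\item[(ii)] If $\theta=0$, $s\le t$, $j\in\{\frac12,\frac32\}$ and $k\in\{0,1\}$, then
\[
\PP\big(\tau_{s+1}g^s=j,\text{ and }\tau_{i+1}g^i>k\text{ for all }i\ne s\big)=\frac{2f(\tau,s)+\Ot(\eps^{1/4})}{\sigma}.
\]
\end{itemize}
\end{lemma}

We prove the proposition by induction on $t$. The event $\cP_0$ consists only of \eqref{Pa}, and it follows from Chernoff's inequality when $p|S_0|\le\beta\sigma$. Suppose that $\PP(\cB_t\setminus\cP_t)\le\delta$. We show that, outside an event of probability $n^{O(1)}(\delta+e^{-c\log^2n})$, the event $\cB_t$ implies \eqref{nonlinear} and the event $\cB_{t+1}$ implies $\cP_{t+1}$. There are only $O(\log\log n)$ steps, so this suffices.

Write $\eps=\eps_t$. Let $X_a$ be the history of $a$ up to day $t$, let $X=(X_a)_{a\in V}$, and let $g_v=(g_v^0,\dots,g_v^t)$. Note that $X$ determines $\cB_t$ and $\cB_{t+1}$. On $\cP_t$, all degrees are $d(1+\Ot(\eps))$. Summing \eqref{Pa} and \eqref{Pb} over $u$ therefore gives
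\begin{equation}\label{global}
|V(\omega)|=n\big(\pi(\omega)+\Ot(\eps)\big),\qquad |V(\omega,s,j,k)|=\tfrac n\sigma\big(f(\omega,s)+\Ot(\eps)\big).
\end{equation}

\subsubsection*{The conditional law of a neighborhood}
Independently of $G$, place each vertex in one of $L=\lceil\sigma\sqrt\eps\rceil$ \emph{blocks}, uniformly at random. Fix a vertex $u$ and a word $\tau'\in\{\pm1\}^{t+1}$. Call $v$ a \emph{candidate} if $v\in N(u)\cap V(\tau')$ and $v\ne w$.

Let $v$ be a candidate, and let $U$ be its block. Let $\cG_v$ be the $\sigma$-field generated by $X$, the blocks, and the status of every pair except the pairs $va$ with $a\notin U\cup\{u,w\}$. Call $a\ne v$ \emph{forced} if, for some $s<t$,
\[
a\in N(v)\text{ and }g_a^s=\tau'_s/2,\qquad\text{or}\qquad a\notin N(v)\text{ and }g_a^s=-\tau'_s/2.
\]
Equivalently, toggling the pair $va$ with $X$ held fixed would change the sign of some $g_a^s$ with $s<t$. Let $P_v$ be the set of forced vertices. Call the vertices outside $P_v\cup U\cup\{u,w\}$ \emph{free}.

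The process has trajectory $X$ if and only if $\sign g_a^s=x_a^{s+1}$ for all $a$ and all $s<t$, with the scores computed from $X$. For $a\ne v$, these constraints involve at most one unexposed pair, namely $va$. When that pair is unexposed, they either determine it ($a$ is forced) or hold for both of its values ($a$ is free). So $\cG_v$ determines the free vertices and the status of all other pairs at $v$. Furthermore,
\begin{quote}
given $\cG_v$, the variables $A_{va}$ with $a$ free are independent Bernoulli variables of mean $p$, conditioned on the event that $\tau'_{s+1}g_v^s>0$ for all $s<t$.
\end{quote}
We may write $g_v=m+\sum_{a\text{ free}}(A_{va}-p)X_a$, where $m$ is $\cG_v$-measurable and
\begin{equation}\label{mdecomp}
m^k=pS_k+\sum_{a\in P_v}(A_{va}-p)x_a^k+\sum_{a\in U\setminus P_v}(A_{va}-p)x_a^k+O(1).
\end{equation}

\subsubsection*{Locating the mean}
Assume $\cB_t\cap\cP_t$. A vertex with scores $\pm\frac12$ on two different days before $t$ lies in some $V(\omega,s,\frac12,0)\setminus V(\omega,s,\frac12,1)$. By \eqref{Pb} and \eqref{global}, there are $\Ot(\eps d/\sigma)$ such vertices in $N(v)$, and $\Ot(\eps n/\sigma)$ in all. The same estimates count the forced neighbors and the forced non-neighbors of $v$. By \eqref{identities}, the first sum in \eqref{mdecomp} equals
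\[
\sum_{s<t}\sum_\omega\omega_kf(\omega,s)\Big[q\,\frac{np}{\sigma}\one_{\omega_{s+1}=\tau'_s}-p\,\frac{nq}\sigma\one_{\omega_{s+1}=-\tau'_s}\Big]+\Ot(\eps\sigma)=\sigma\sum_{s<k}r_{ks}\tau'_s+\Ot(\eps\sigma).
\]

For the second sum, condition on $G$ and use the randomness of the blocks. Since $\sum_\omega\pi(\omega)\omega_k=0$, estimates \eqref{Pa} and \eqref{global} give $\sum_a(A_{va}-p)x_a^k=\Ot(\eps d)$. Hence the second sum has mean $\Ot((\eps d+\sigma)/L)=\Ot(\sqrt\eps\,\sigma)$. Its terms are independent, and their second moments sum to $O(d/L)$. Recall that $\eps\ge\sigma^{-1/10}$. By Freedman's inequality, outside an event of probability $n^{O(1)}e^{-c\log^2n}$, the following hold for every $v$ and $k$:
\[
\text{the second sum is }\Ot(\sqrt\eps\,\sigma),\qquad |U|=O(n/L),\qquad |N(v)\cap U|=O(d/L).
\]
Let $\mathcal K$ be the intersection of this event with $\cB_t\cap\cP_t$.

On $\mathcal K$, the histories of the free vertices and the vector $m$ satisfy the hypotheses of Lemma \ref{lem:row} with $\theta=pS_t/\sigma$. If $\cB_{t+1}$ also holds, they satisfy them with $\theta=0$.

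\subsubsection*{From conditional probabilities to counts}
Let $E$ be a set of score vectors. Suppose that, on $\mathcal K$, every candidate has $\PP(g_v\in E\mid\cG_v)\in[y_-,y_+]$, where $y_\pm$ depend only on $X$. Let $n_c$ be the number of candidates. We claim that, outside an event of probability $n^{O(1)}(\delta+e^{-c\log^2n})$, on $\cB_t$ the number of candidates with $g_v\in E$ is within
\begin{equation}\label{fluct}
\Ot\big(\sqrt{Ln_cy_+}+L\big)
\end{equation}
of the interval $[n_cy_-,n_cy_+]$.

To see this, fix a block. First expose $X$, the blocks, the pairs at $u$ and $w$, and the pairs inside the block. Then expose the neighborhoods of its candidates one at a time. Everything exposed before the turn of $v$ is $\cG_v$-measurable, and the turn of $v$ reveals $g_v$. By Markov's inequality, outside an event of probability $n^{O(1)}\PP(\cB_t\setminus\mathcal K)$, on $\cB_t$ the conditional probability of $\mathcal K^c$ is at most $n^{-2}$ before every turn. By the tower property, the conditional probability of $g_v\in E$ is then within $n^{-2}$ of $[y_-,y_+]$. Apply Freedman's inequality, stopping if this ever fails. Summing over the blocks by Cauchy--Schwarz gives \eqref{fluct}. The argument also works with $\cG_v$ replaced by any larger $\sigma$-field.

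\subsubsection*{Completing the induction}
Let $\tau=(\tau',\pm1)$. By \eqref{Pa}, $n_c=d(\pi(\tau')+O(\eps))$.

First suppose $\pi(\tau')\ge\eps^{1/4}$. On $\mathcal K$, the conditional probabilities we need are ratios of the quantities in Lemma \ref{lem:row}, with denominator $2\pi(\tau')(1+\Ot(\eps^{1/4}))$. Multiplying by $n_c$ and using \eqref{fluct}, we obtain
\begin{equation}\label{newa}
|N(u)\cap V(\tau)|=d\big(\pi_{\theta e_t}(\tau)+\Ot(\eps^{1/4})\big).
\end{equation}
On $\cB_{t+1}$ we may take $\theta=0$, and we also obtain
\begin{equation}\label{newb}
|N(u)\cap V(\tau,s,j,k)|=\tfrac d\sigma\big(f(\tau,s)+\Ot(\eps^{1/8})\big)\qquad(s\le t).
\end{equation}
Indeed, the error \eqref{fluct} is $\Ot(\sigma^{3/2})$ in \eqref{newa}. In \eqref{newb} we have $n_cy_+=\Ot(\sigma)$, so it is $\Ot(\eps^{1/4}\sigma)$.

Now suppose $\pi(\tau')<\eps^{1/4}$, which forces $t\ge1$. Then \eqref{newa} is trivial. By Lemma \ref{lem:gauss}(ii), $f(\tau,s)$ and $f(\tau',s)$ are $\Ot(\eps^{1/8})$, so for \eqref{newb} we need only an upper bound. For $s<t$ it follows from \eqref{Pb}, because $V(\tau,s,j,k)\subseteq V(\tau',s,j,0)$.

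For $s=t$, let $F_\pm$ be the set of free vertices with history $(1,\dots,1,\pm1)$. Enlarge $\cG_v$ by revealing $|N(v)\cap(F_+\cup F_-)|$ and the pairs from $v$ to all other free vertices. This determines $g_v^0,\dots,g_v^{t-1}$. Hence $|N(v)\cap F_+|$ is now hypergeometric, and $g_v^t$ is twice this variable plus a constant. On $\mathcal K$, Lemma \ref{lem:gauss}(iii), \eqref{Pa} and \eqref{global} give $|F_\pm|\ge n/\Lambda^{O(1)}$ and $|N(v)\cap(F_+\cup F_-)|\sim p|F_+\cup F_-|$. The variance is therefore at least $\sigma^2/\Lambda^{O(1)}$, and the conditional probability that $|g_v^t|=j$ is $\Ot(1/\sigma)$. As $n_c=O(\eps^{1/4}d)$, estimate \eqref{fluct} gives \eqref{newb}.

We take a union bound over $u,\tau,s,j,k$. Since $\Ot(\eps^{1/8})\le\eps_{t+1}$, estimates \eqref{newa} and \eqref{newb} give $\cP_{t+1}$ on $\cB_{t+1}$. Summing \eqref{newa} over $u$ and using $\Psi_t(\theta)=\sum_\tau\tau_{t+1}\pi_{\theta e_t}(\tau)$ gives \eqref{nonlinear} on $\cB_t$. \qed

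\subsection*{Proof of Proposition \ref{prop:linear}}
Let $\kappa(y)=\max(-1,\min(y,1))$. Let $\psi:\mathbb R\to[0,1]$ be even and $1$-Lipschitz, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. For any system define
\[
F=\kappa\Big(\frac{S_{t+1}-a_tS_t}{\lambda_{t+1}}\Big)\prod_{s=1}^t\psi\Big(\frac{S_s}{\lambda_s\log n}\Big).
\]
The numbers $\lambda_s$ keep their given values throughout. We consider only systems with $|S_0|\le\Delta$, and we note that $\Delta\le\lambda_t$. We will prove that, for ordinary majority dynamics,
\begin{equation}\label{L2}
\EE F^2=O(T_*^2/\log^2n).
\end{equation}

This implies the proposition. The hypothesis also holds for all smaller values of $t$. So with high probability $|F|<(\log n)^{-1/2}$ for all these values at once. By Lemma \ref{lem:first}, we may also assume $|S_1|\le\frac12\lambda_1\log n$. Induction on $s$ then shows that all the factors $\psi$ equal $1$ and that $|S_s-M_sS_1|\le(s-1)\lambda_s(\log n)^{-1/2}$.

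\subsubsection*{How a small change spreads}
For $D\subseteq V$, let $\exc(D)=\sum_v(|N(v)\cap D|-1)_+$. With overwhelming probability,
\begin{equation}\label{exc}
\exc(D)\le|D|\big(\log^2n+O(|D|np^2)\big)\qquad\text{whenever }|D|\le1/p.
\end{equation}
Indeed, fix $D$ of size $k\le1/p$. The terms with $v\notin D$ are independent, and each has exponential moment $\EE e^{(\Bin(k,p)-1)_+}\le e^{O(k^2p^2)}$. The terms with $v\in D$ sum to at most twice the number of edges inside $D$. Hence $\EE e^{\exc(D)}\le e^{O(k^2np^2)}$, and Markov's inequality with a union bound gives \eqref{exc}.

Call a system, together with its graph, \emph{good} if \eqref{exc} holds and $\cB_{t+1}$ implies $\cP_{t+1}$. By Proposition \ref{prop:counts}, any system is good with overwhelming probability. This remains true after conditioning on the status of one pair.

\begin{lemma}\label{lem:spread}
Consider two good systems with values $F$ and $F'$. Let $D_s$ be the set where their colorings differ on day $s$.
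\begin{itemize}
\item[(i)] If the graphs are equal and $|D_1|=1$, then $|F-F'|=O\big(T_*/(\lambda_1\log n)\big)$.
\item[(ii)] If the graphs differ in one pair $e$ and $D_1=\emptyset$, then $|F-F'|=\Ot\big(1/(\sigma\lambda_1)\big)$. Moreover $F=F'$ unless, in each system, $\cP_{t+1}$ holds and an endpoint of $e$ has score $\pm\frac12$ on one of the days $1,\dots,t$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $F\ne0$. Then the first system has $|S_s|\le2\lambda_s\log n$ for $1\le s\le t$, so it satisfies $\cB_{t+1}$ and $\cP_{t+1}$. By \eqref{Pb} and \eqref{identities}, on each day $s\le t$ every vertex has $(1+O(1/\Lambda))a_s$ neighbors with score in $(0,2)$. The same holds for $(-2,0)$.

Let $1\le s\le t$, and let $v$ lie neither in $D_s$ nor in the altered pair. If $v$ has no neighbor in $D_s$, then $v\notin D_{s+1}$. If it has exactly one such neighbor $y$, then $v\in D_{s+1}$ if and only if $0<x_y^sg_v^s<2$. Accounting for the remaining vertices, we get
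\begin{equation}\label{growth}
|D_{s+1}|=(1+O(1/\Lambda))\,a_s|D_s|+O\big(|D_s|+\exc(D_s)\big)+O(1),
\end{equation}
where the last term is absent in case (i).

We have $\exc(D_1)=0$. Suppose that $2\le s\le t$ and $|D_s|\le2M_s$. The hypothesis of the proposition gives $M_s\le\beta/\sqrt p$, so \eqref{exc} applies to $D_s$. Since $M_s\ge a_1\ge\sigma/\Lambda$, it also gives $p\sqrt n=\Ot(\beta)$. Hence
\[
|D_s|np^2\le2\beta\sqrt{np}\cdot p\sqrt n=\Ot(\beta^2\sigma).
\]
So the term $O(|D_s|+\exc(D_s))$ in \eqref{growth} is $O(a_s|D_s|/\Lambda)$. By induction, the bound $|D_s|\le2M_s$ persists for all $s\le t+1$.

In case (i) this gives $|D_s|=(1+o(1))M_s$ and $|D_{t+1}|-a_t|D_t|=O(M_{t+1}/\Lambda)$. The dynamics is monotone, so the two leads on day $s$ differ by $2|D_s|$, always in the same direction. The argument of $\kappa$ therefore changes by $O(1/(\Lambda\lambda_1))$, and each factor $\psi$ changes by $O(1/(\lambda_1\log n))$. This proves (i).

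In case (ii), \eqref{growth} gives $|D_s|\le O(1)^sM_s/a_1=\Ot(M_s/\sigma)$, and the bound on $|F-F'|$ follows. The second system has $|S_s|\le3\lambda_s\log n$, so it too satisfies $\cB_{t+1}$ and $\cP_{t+1}$. Finally, the colorings can first diverge only at an endpoint of $e$ whose score is $\pm\frac12$ in both systems.
\end{proof}

\subsubsection*{The mean of $F$}
We turn a blue vertex $w$ red in $n$ stages. One vertex at a time, switch on the offsets $h_v=2A_{vw}$ for $v\ne w$, and $h_w=1$. The final system agrees with the recolored one from day $1$ on.

The stage of $v$ can change the day-one coloring only at $v$. By the local limit bound, it does so with probability $O(p/\sigma)$, or $O(1/\sigma)$ if $v=w$. By Lemma \ref{lem:spread}(i), the whole recoloring changes $\EE F$ by $O(a_0T_*/(\lambda_1\log n))$. A sequence of $\Delta$ recolorings takes the initial lead from $-\Delta$ to $\Delta$, and $F$ changes sign when the colors are exchanged. As $a_0\Delta\le\lambda_1$, we conclude that
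\[
\EE F=O(T_*/\log n).
\]

\subsubsection*{The variance of $F$}
We use a standard identity from $p$-biased Fourier analysis (see \cite{Chatterjee,OD}). Let $G^{(z)}$ be obtained from $G$ by resampling each pair independently with probability $z$. For a function $H$ of the graph, put
\[
\|H\|_*^2=\sum_{\mathcal E}\frac{\widehat H(\mathcal E)^2}{|\mathcal E|+1}=\int_0^1\EE\big[H(G)H(G^{(z)})\big]\,dz,
\]
where $\mathcal E$ ranges over sets of pairs. The first expression shows that this is a norm and that $\|H\|_*\le\|H\|_2$. The second shows that $|H|\le H'$ implies $\|H\|_*\le\|H'\|_*$. Write $\partial_eF=F(G+e)-F(G-e)$. Comparing Fourier coefficients gives
\begin{equation}\label{varid}
\Var F=pq\sum_e\|\partial_eF\|_*^2.
\end{equation}

Let $e=uv$. We pass from $G+e$ to $G-e$ in three steps. First switch on $h_u=-x_v^0$. Next switch on $h_v=-x_u^0$. Finally delete $e$ and both offsets, which leaves the day-one coloring unchanged.

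Let $E_u$ be the event that $|g_u^0|=\frac12$ in $G-e$, and define $E_v$ likewise. Let $H_e$ be the event that, in $G-e$, the event $\cP_{t+1}$ holds and $u$ or $v$ has score $\pm\frac12$ on one of the days $1,\dots,t$. By Lemma \ref{lem:spread}, with overwhelming probability,
\[
|\partial_eF|\le O\Big(\frac{T_*}{\lambda_1\log n}\Big)(\one_{E_u}+\one_{E_v})+\Ot\Big(\frac1{\sigma\lambda_1}\Big)\one_{H_e}.
\]
Given $G$, each pair of $G^{(z)}$ is an independent Bernoulli variable of variance at least $zpq$. The local limit bound therefore gives
\[
\|\one_{E_u}\|_*^2\le\int_0^1O\Big(\frac1\sigma\Big)\cdot O\Big(\frac1{\sigma\sqrt z}\Big)\,dz=O(\sigma^{-2}).
\]
This saves a factor of $\sigma$ over the bound $\|\one_{E_u}\|_2^2$, which is what the Efron--Stein inequality would use.

The event $H_e$ is independent of the status of $e$. On $\cP_{t+1}$, at most $\Ot(n/\sigma)$ vertices have a score $\pm\frac12$ by day $t$. Hence
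\[
pq\sum_e\PP(H_e)=p\sum_e\PP(H_e,\ e\notin G)=\Ot(pn^2/\sigma)=\Ot(n\sigma).
\]
Substituting into \eqref{varid}, and using $|F|\le1$ and $\lambda_1^2\ge n$, we obtain
\[
\Var F=O\Big(\frac{n^2pq\,T_*^2}{\sigma^2\lambda_1^2\log^2n}\Big)+\Ot\Big(\frac{n\sigma}{\sigma^2\lambda_1^2}\Big)+n^{-\omega(1)}=O\Big(\frac{T_*^2}{\log^2n}\Big).
\]
Together with the bound on the mean, this proves \eqref{L2}. \qed

\section{Proof of Theorem \ref{thm:dayone}}\label{sect:dayone}
Pass to a subsequence on which $p\Delta/\sigma$ is bounded or tends to infinity. In the first case $\nu\sim n\mu=\Theta(n)$, and the result is \cite[Theorem 1]{BD}. So suppose $p\Delta/\sigma\to\infty$. By Chebyshev's inequality, $y_v:=\PP(v\in B_1)$ tends to $0$ uniformly in $v$. Thus $\nu=(1+o(1))\sum_vy_v$.

Let $W_v$ indicate that $v$ keeps its color on the first day. Each $W_v$ is increasing in the edges within a color class and decreasing in the edges between the classes. So the $W_v$ are associated. It suffices to prove that
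\begin{equation}\label{cov}
\sum_{u\ne v}\Cov(W_u,W_v)=o(\nu).
\end{equation}
Indeed, $|B_1|$ is a constant plus a signed sum of the $W_v$, so \eqref{cov} gives the variance. By Newman's inequality, the characteristic function of $|B_1|$ at $z$ is within $o(z^2\nu)$ of that of a sum of independent Bernoulli variables with means $y_v$. The Gaussian and Poisson limits follow.

Let $r=|R_0|$ and $b=|B_0|$. The variables $W_u$ and $W_v$ share only the pair $uv$. Let $\iota$ be the probability that toggling this pair changes $W_v$. It depends only on the unordered pair of initial colors, and $\Cov(W_u,W_v)=pq\,\iota^2$. The sum in \eqref{cov} is therefore
\[
pq\big[r(r-1)\iota_{RR}^2+2rb\,\iota_{RB}^2+b(b-1)\iota_{BB}^2\big].
\]
Fix $v$ and $m$ pairs at $v$ with the same influence $\iota$, and let $N$ be the number of edges among them. If $mpq\ge1$, H\"older's inequality gives
\[
mpq\,\iota=|\Cov(\one_{v\in B_1},N)|\le y_v^{3/4}\|N-\EE N\|_4=O\big(y_v^{3/4}\sqrt{mpq}\big).
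\]
Thus $mpq\,\iota^2=o(y_v)$. Taking $v$ red with $m=r-1$, and $v$ blue with $m=r$, handles the first two terms. Taking $v$ blue with $m=b-1$ handles the third, unless $(b-1)pq<1$.

In that remaining case $b\le n/4$, so each blue $v$ has $y_v\le e^{-cd}$ by Chernoff's inequality. For $b\ge2$ we have
\[
\iota_{BB}=\PP\big(\Bin(r,p)=\Bin(b-2,p)+1\big)\le2d\,y_v.
\]
For $p\ge1/2$ this holds because $p\,\iota_{BB}\le y_v$. For $p\le1/2$ it holds because $\PP(\Bin(r,p)=k+1)\le2d\,\PP(\Bin(r,p)=k)$. So $(b-1)pq\,\iota_{BB}^2\le4d^2y_v^2=o(y_v)$, which completes the proof of \eqref{cov}. \qed

\section{Applications}\label{sect:apps}

\subsection*{Proof of Theorem \ref{thm:winner}}
We use the two cases of Section \ref{sect:main}, which allowed any $\Delta$. In Case 1, Lemma \ref{lem:takeover} applies to the leading color from day $1$. In Case 2, estimate \eqref{linear} shows that the lead keeps the sign of $S_1\ne0$ and grows by a factor $(1+o(1))a_s\ge2$ on each day up to $T$. Then either Lemma \ref{lem:takeover} applies at once, or \eqref{laststep} gives one further increase with the same sign, after which the lemma applies. Since $T\le2+\log n/\log\sigma$, the bound on the number of days follows.

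Hence $\PP(\text{red wins})=\PP(S_1>0)+o(1)$. If $p\Delta/\sigma\to0$, Lemma \ref{lem:first} shows that this is $\Phi(\alpha)+o(1)$. If $p\Delta/\sigma$ is bounded away from $0$, then $\alpha\to\infty$ and both quantities tend to $1$. \qed

\subsection*{Proof of Corollary \ref{cor}}
Part (a) is immediate from the formula in Theorem \ref{thm:winner}. For (b), condition on the coloring. With high probability its lead has absolute value at least $\sqrt n\,(q/d)^{1/4}$, and then $\alpha\ge\sqrt{2/\pi}\,(d/q)^{1/4}\to\infty$. \qed

\section{Appendix}

\subsection*{Proof of Lemma \ref{lem:gauss}}
Write $Q^{(t)}=(Q_{sk})_{s,k\le t}$. We show by induction on $t$ that $Q^{(t)}$ is nonsingular with nonnegative entries, that $r_{ts}\ge0$, and that
\begin{equation}\label{rho}
\rho_t\ge f\big((1,\dots,1),t\big)\ge\exp\big(-C(t+1)4^t\big),
\end{equation}
where the word has length $t+2$ and $C$ is absolute. The case $t=0$ is clear. Assume these statements for all smaller indices.

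\paragraph*{Positivity.} The signs $\xi_0,\dots,\xi_t$ are increasing functions of the associated variables $\xi_0,\varphi_0,\dots,\varphi_{t-1}$. Hence $r_{ts}\ge0$ and $Q_{st}\ge0$. If $\xi_0=1$ and $\varphi_0,\dots,\varphi_{t-1}$ are all positive, then $\xi_0=\dots=\xi_t=1$. By association, this has probability at least $2^{-t-1}$.

\paragraph*{Nonsingularity.} Let $v_s$ be the squared $L^2$ distance from $\xi_s$ to the span of $\xi_0,\dots,\xi_{s-1}$. It is also the conditional variance of $\varphi_s$ given $\varphi_0,\dots,\varphi_{s-1}$. Write $\varphi_{t-1}$ as a linear combination of the earlier $\varphi_s$ plus $\sqrt{v_{t-1}}\,\zeta$. The standard Gaussian $\zeta$ is independent of $\xi_0,\dots,\xi_{t-1}$. Gaussian integration by parts gives $\EE\xi_t\zeta=2\rho_{t-1}\sqrt{v_{t-1}}$. Therefore
\begin{equation}\label{innov}
v_t\ge4\rho_{t-1}^2v_{t-1}>0.
\end{equation}

\paragraph*{The density at zero.} Put $\chi_s=\sum_kr_{sk}$, $\ell_s=\|\xi_s-\xi_t\|_2$ and $M=2^{(t+1)/2}$. By integration by parts, $\sum_kr_{sk}\varphi_k$ is the orthogonal projection of $\xi_s$ onto the linear span of the $\varphi_k$. The sequences $(\xi_k)$ and $(\varphi_k)$ have the same covariances, so
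\[
\Big\|\sum_k(r_{tk}-r_{sk})\xi_k\Big\|_2\le\ell_s,\qquad\Big\|\sum_kr_{tk}\xi_k\Big\|_2\le1.
\]
Restricting to the event $\xi_0=\dots=\xi_t=1$, whose probability is at least $M^{-2}$, we get
\[
|\chi_t-\chi_s|\le M\ell_s,\qquad 0\le\chi_t\le M.
\]

Let $\mathcal A$ be the event $\xi_0=\dots=\xi_t$. Take a centered Gaussian vector $(\varphi_0,\dots,\varphi_{t-1},W,W')$ with the covariances of $(\xi_0,\dots,\xi_{t-1},\xi_t\one_{\mathcal A},\xi_t\one_{\mathcal A^c})$, and put $\varphi_t=W+W'$. Then $W$ has variance in $[2^{-t},1]$. It is independent of $W'$ and of all the differences $\varphi_s-\varphi_t$.

These differences have standard deviations $\ell_s>0$. Their covariances are nonnegative, because $(\xi_s-\xi_t)(\xi_k-\xi_t)\ge0$ pointwise. By association,
\[
\PP(\varphi_s-\varphi_t>M\ell_s\text{ for all }s<t)\ge\Phi(-M)^t\ge\exp(-O(tM^2)).
\]
At least half of this probability remains if we also require $|W'|\le C'\sqrt{t+1}\,M$, for a large absolute constant $C'$. On the resulting event, the conditional density of $\varphi_t$ at $-\chi_t$ is the density of $W$ at $-\chi_t-W'$. This is at least $\exp(-O((t+1)4^t))$. Also, on this event, $\varphi_t=-\chi_t$ implies
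\[
\varphi_s+\chi_s=(\varphi_s-\varphi_t)+(\chi_s-\chi_t)>0\qquad\text{for all }s<t.
\]
This proves \eqref{rho} and completes the induction.

\paragraph*{The stated bounds.} We have $\det Q^{(t)}=v_0\cdots v_t$, and every eigenvalue is at most $t+1$. So \eqref{rho} and \eqref{innov} show that the least eigenvalue is at least $\exp(-O((t+1)^34^t))$.

For $\tau$ of length $t+2$, the quantity $2\pi_\theta(\tau)$ is the $N(\theta,Q^{(t)})$ measure of a fixed set. Differentiating the Gaussian density bounds its first and second partial derivatives by $O(\|(Q^{(t)})^{-1}\|)$. With \eqref{identities}, this also bounds $\rho_t$ from above. A nonnegative function $H$ on $\mathbb R$ with $|H''|\le K$ satisfies $H'(0)^2\le2KH(0)$, and this gives the bound on $f(\tau,s)$ in (ii). Finally, the two words in (iii) have the same value of $f(\tau,t)$, so (iii) follows from that bound and \eqref{rho}. All of these estimates hold with $K_t$ once $C_1$ is large enough. \qed

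\subsection*{Proof of Lemma \ref{lem:row}}
Let $Y=(\varphi_k+\sum_{s<k}r_{ks}\tau'_s)_{k\le t}$. The vector $g/\sigma$ has covariance $Q^{(t)}+\Ot(\eps)$, and its mean is given by \eqref{mean}. By Lemma \ref{lem:gauss}(i) and Bentkus's inequality, on convex sets its law is within $\Ot(1/\sigma)$ of the Gaussian law with the same mean and covariance. By Pinsker's inequality, that Gaussian law is within $\Ot(\eps^{1/2})$ in total variation of the law of $Y+\theta e_t$. Hence
\begin{equation}\label{convex}
\PP(g/\sigma\in\mathcal C)=\PP(Y+\theta e_t\in\mathcal C)+\Ot(\eps^{1/2})\qquad\text{for all convex }\mathcal C.
\end{equation}
This proves (i).

For (ii), let $E\subseteq(\mathbb Z+\frac12)^{t+1}$ be the set in question, and put $\ell=\lceil\sigma\eps^{1/4}\rceil$. Let $\one$ be the all-ones vector, and let $N$ be the sum of $I_a$ over the indices with $X_a=\one$. Then $g-N\one$ is independent of $N$. By Lemma \ref{lem:gauss}(iii), the binomial variable $N$ has standard deviation $\sigma_+\ge\sigma/\Lambda^{O(1)}$, and in particular $\sigma_+\ge\ell$.

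For $|l-\EE N|\le\sigma_+\log n$ and $0\le z<\ell$, multiplying the ratios of consecutive binomial probabilities gives $\PP(N=l+z)=(1+\Ot(\eps^{1/4}))\PP(N=l)$. The other values of $l$ contribute at most $n^{-10}$ to either side. Therefore
\[
\PP(g\in E+z\one)=(1+\Ot(\eps^{1/4}))\,\PP(g\in E)+O(n^{-10})\qquad(z=0,1,\dots,\ell-1).
\]
These $\ell$ translates of $E$ are disjoint. Their union consists of the points of $(\mathbb Z+\frac12)^{t+1}$ in the convex set
\[
\mathcal C=\big\{y:\ 0\le y_s-\tau_{s+1}j<\ell,\ \text{ and }\ \tau_{i+1}(y_i-y_s+\tau_{s+1}j)>k\text{ for all }i\ne s\big\}.
\]
We compute $\PP(\sigma Y\in\mathcal C)$ by integrating over the value of $Y_s$, which ranges over an interval of length $\ell/\sigma$. The integrand is $2\tau_{s+1}\,\partial\pi_{\theta'}(\tau)/\partial\theta'_s$, evaluated at a point $\theta'$ whose coordinates are $O(\ell/\sigma)$. By Lemma \ref{lem:gauss}(ii), it equals $2f(\tau,s)+\Ot(\eps^{1/4})$. So \eqref{convex} gives
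\[
(1+\Ot(\eps^{1/4}))\,\ell\,\PP(g\in E)=\frac\ell\sigma\big(2f(\tau,s)+\Ot(\eps^{1/4})\big)+\Ot(\eps^{1/2}).
\]
Dividing by $\ell$ proves (ii). \qed

\end{document}
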